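\documentclass[11pt,a4paper]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\df}{\mathsf{d}}

\begin{document}

\title[Focusing rates for the PME with an elongated hole]{Sharp focusing rates for the Porous Medium equation with an elongated hole}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For $m>1$, we consider solutions to the Porous Medium equation (PME)
\[
\partial_t u=\Delta u^m \quad\text{in } \RR^2,\quad t>0,
\]
which vanish initially in a bounded hole, and we describe how the hole disappears at the focusing time $T$. Circular holes shrink in a self-similar way. Relying on numerical experiments and formal expansions, Angenent, Aronson, Betel\'u and Lowengrub predicted in 2001 that the minor and major axes of an elongated hole are instead of orders $T-t$ and $\sqrt{T-t}$, for every $m$. We prove this for a class of symmetric and monotone data which contains elliptical holes of any nonzero eccentricity. In particular, radial focusing is nonlinearly unstable. The proof compares the derivatives of a potential in \emph{relative error} up to the \emph{free boundary}, and uses no regularity of the latter.
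\end{abstract}

\section{Introduction}

This paper is about the \emph{focusing}, or hole-filling, problem for the Porous Medium equation (PME)
\begin{equation}\label{eq:PME}
\begin{cases}
\partial_t u=\Delta u^m &\text{in } \RR^2\times(0,\infty),\\
u(X,0)=u_0(X) &\text{in } \RR^2,
\end{cases}
\end{equation}
where $m>1$ and $X=(x,y)$. We make three assumptions on the initial datum.
\begin{itemize}
\item[(A1)] $u_0$ is continuous, bounded and nonnegative. Its zero set is bounded and contains a neighbourhood of the origin.
\item[(A2)] $u_0$ is even in $x$ and in $y$, and nondecreasing in $|x|$ and in $|y|$.
\item[(A3)] For every $r>0$, the function $\theta\mapsto u_0(r\cos\theta,r\sin\theta)$ is nonincreasing in $[0,\pi/2]$, and $u_0$ is not radial.
\end{itemize}
The last one expresses that the datum is \emph{elongated} along the $y$-axis. The model case is
\begin{equation}\label{eq:ellipse}
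u_0(x,y)=g\Big(\frac{x^2}{a_0^2}+\frac{y^2}{b_0^2}\Big),\qquad 0<a_0<b_0,
\end{equation}
with $g$ continuous, bounded, nondecreasing and vanishing exactly in $[0,1]$.

Since propagation has finite speed, the \emph{hole} $H(t):=\{u(\cdot,t)=0\}$ survives for a while, but it is eventually filled. We define the \emph{arrival time} and the \emph{focusing time} by
\[
\tau(X):=\inf\{t>0:u(X,t)>0\},\qquad T:=\tau(0)\in(0,\infty),
\]
so that $H(t)=\{\tau\ge t\}$ for $t>0$. We denote by $a(t)$ and $b(t)$ the half-lengths of the intersections of $H(t)$ with the $x$-axis and the $y$-axis. Focusing is the basic mechanism by which solutions to the PME develop singularities in several dimensions, and the question is how $H(t)$ collapses as $t\to T^-$. We refer to \cite{Aronson} and \cite[Chapter 19]{Vazquez} for surveys. We now set up the problem, review what is known and state our result.

\subsection*{The transformed problem.} We work with the potential
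\begin{equation}\label{eq:potential}
w(X,t):=\int_0^t u^m(X,s)\,ds .
\end{equation}
In the interior of the initial hole it satisfies
\begin{equation}\label{eq:dual}
\Delta w=u,\qquad w_t=u^m=(\Delta w)^m,
\end{equation}
and it has the same zero set as $u$. The shape of its level curves is encoded in the functions
\begin{equation}\label{eq:xieta}
\xi:=\frac{w_x}{x},\qquad \eta:=\frac{w_y}{y},\qquad \Theta:=yw_x-xw_y=xy(\xi-\eta).
\end{equation}
Indeed, if these curves are homothetic ellipses, then $\eta/\xi$ is the square of the ratio between their horizontal and vertical axes.

\subsection*{The work of Aronson, Graveleau and Angenent.} The radial theory rests on a family of self-similar solutions of the second kind.

\begin{thm}(\cite{AG})\label{thm:AG}
There exist $\alpha_*=\alpha_*(m)\in(1,2)$ and a one-parameter family of radial self-similar solutions to the PME in $\RR^2\times(-\infty,T)$ whose holes are the discs of radius $c\,(T-t)^{1/\alpha_*}$, $c>0$.
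\end{thm}

Angenent and Aronson \cite{AA1} proved that these solutions give the leading order behaviour of radial focusing. Later they constructed non-radial self-similar solutions with dihedral symmetry, which bifurcate from the radial ones \cite{AA2}. The linearized and numerical studies \cite{BAA,ABH} indicate that the solutions of Theorem \ref{thm:AG} are unstable under elliptical perturbations.

\subsection*{The work of Angenent, Aronson, Betel\'u and Lowengrub.} The fate of such perturbations was investigated in \cite{AABL}, for elongated holes which are symmetric with respect to both axes. Adaptive numerical simulations and formal asymptotics led to the prediction
\begin{equation}\label{eq:conj}
a(t)\asymp T-t,\qquad b(t)\asymp\sqrt{T-t}\qquad\text{as } t\to T^-,
\end{equation}
for all $m>1$. Here $\asymp$ means that the quotient stays between two positive constants. Thus the exponent $\alpha_*$ should leave no trace, and focusing should not be self-similar. We know of no proof of \eqref{eq:conj}, nor of the weaker assertion that $b(t)/a(t)$ is unbounded.

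\subsection*{The work of Audrito, G\'arriz and Quir\'os.} Barriers resembling ours appear in a different problem. In \cite{AGQ} the PME is posed in a tube, where solutions behave like a traveling wave in logarithmic time. Building on an idea of Bir\'o \cite{Biro}, the authors perturb this wave simultaneously in amplitude and in position. Thanks to the homogeneity of the equation, a gap in amplitude can then be traded for a displacement of the front. In this way a bound in relative error in the core of the tube yields a uniform bound for the free boundary, provided that the defect of the barrier is integrable in the logarithmic variable.

In logarithmic polar coordinates the punctured plane is also a tube, and the solutions of Theorem \ref{thm:AG} are traveling waves in it. They are unstable, so we do not use them as barriers. One of our barriers can be viewed as an infinitesimal modulation of the solution itself. The first variation of $f\,w(X,\kappa t)$ at $f=\kappa=1$ is a combination of $w$ and $tw_t$. It is a strict subsolution of the linearized equation when the amplitude $f$ grows faster than the scaling of the PME requires, and this carries interior inequalities to the free boundary (Lemma \ref{lem:lower}). A barrier with a defect which is integrable in $\ln x$ then gives the exact exponents (Section \ref{sec:proof}).

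\subsection*{Our main result.} We prove \eqref{eq:conj}, together with bounds for the whole hole.

\begin{thm}\label{thm:main}
Let $m>1$ and let $u$ be the solution to \eqref{eq:PME} with a datum satisfying {\rm(A1)--(A3)}. There exist $\rho>0$ and $C\ge1$, depending on $m$ and $u_0$, such that the following holds.

\noindent{\rm (i)} For every $(x,y)\in B_\rho$,
\begin{equation}\label{eq:main}
C^{-1}\big(|x|+y^2\big)\le T-\tau(x,y)\le C\big(|x|+y^2\big).
\end{equation}

\noindent{\rm (ii)} For every $t<T$ close enough to $T$,
\[
\big\{|x|+y^2\le C^{-1}(T-t)\big\}\subset H(t)\subset\big\{|x|+y^2\le C(T-t)\big\}.
\]
In particular \eqref{eq:conj} holds, and $b(t)/a(t)\asymp(T-t)^{-1/2}$.
\end{thm}

The theorem is not perturbative: in \eqref{eq:ellipse} the quotient $b_0/a_0$ can be any number larger than one. Letting it tend to one, we see that every radially nondecreasing datum satisfying (A1) is a uniform limit of data whose holes become infinitely eccentric. Hence radial focusing is nonlinearly unstable for every $m>1$. We do not prove that the quotients in \eqref{eq:conj} have limits, and we do not treat data without symmetries or higher dimensions.

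Besides \cite{Biro}, we borrow Aleksandrov's reflection, the use of inequalities between derivatives to control the free boundary of the PME \cite{CVW}, and the semiconvexity and localization arguments of the obstacle problem \cite{Caffarelli}. The main new point is that, at a point where $\eta/\xi$ is extremal, the mixed derivative $w_{xy}$ acts as a strict damping of this quotient.

\subsection*{Structure of the paper.} In Section \ref{sec:fixed} we compare the derivatives of $w$ in a fixed disc and obtain $\eta/\xi\le\varrho_0<1$. In Section \ref{sec:flat} we prove that $\eta/\xi$ tends to zero at the origin. In Section \ref{sec:proof} we improve this to $\eta/\xi\le C(|x|+y^2)$ and deduce Theorem \ref{thm:main}.

\section{Estimates in relative error in a fixed disc}\label{sec:fixed}

We use the following standard facts, for which we refer to \cite{Vazquez}. Problem \eqref{eq:PME} has a unique bounded continuous weak solution, and the comparison principle holds. The solution is smooth where it is positive, it propagates with finite speed, it is eventually positive at each point, and $t^{1/(m-1)}u$ is nondecreasing in $t$. We also use the interior H\"older estimate \cite{DF}: a weak solution with $0\le u\le M$ in $B_1\times(-1,0]$ is bounded in $C^\alpha(B_{1/2}\times[-1/2,0])$, where $\alpha\in(0,1)$ and the bound depend only on $m$ and $M$.

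Fix $R,t_*>0$ such that $u=0$ in $B_{2R}\times[0,t_*]$. In $B_{2R}$ we extend $u$ and $w$ by zero to negative times, so that \eqref{eq:dual} holds for all $t$. The monotonicity in time gives
\begin{equation}\label{eq:time}
u(X,s)\le Cu(X,t),\qquad w(X,t)\le Cw_t(X,t)\qquad\text{for } X\in B_{2R},\ s\le t\le 2T .
\end{equation}
By the H\"older estimate and Schauder theory, $w$, $w_t$, $\nabla w$ and $D^2w$ are continuous in $B_{2R}\times\RR$. All of them vanish where $u=0$, because there $w(\cdot,t)$ has a minimum and $\Delta w=0$.

Where $u>0$ the potential is smooth. Setting
\[
\df:=mu^{m-1},\qquad \LL:=\partial_t-\df\,\Delta,
\]
and differentiating \eqref{eq:dual}, we find
\begin{equation}\label{eq:lin}
\begin{gathered}
\LL w_t=\LL w_x=\LL w_y=\LL\Theta=0,\qquad \LL w=-(m-1)w_t,\\
\LL w_{ee'}=m(m-1)u^{m-2}u_eu_{e'}\quad\text{for all directions } e,e'\in\RR^2.
\end{gathered}
\end{equation}
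We will repeatedly use that $\LL Z\le 0$ at a point $(X_0,t_0)$ with $u>0$ where a smooth function $Z$ has a local minimum relative to $\{t\le t_0\}$. We write $\QQ:=\{x>0,\,y>0\}$.

\begin{lem}\label{lem:mono}
For every $t>0$, the functions $u(\cdot,t)$ and $w(\cdot,t)$ are even in $x$ and $y$, nondecreasing in $|x|$ and $|y|$, and nonincreasing in $\theta\in[0,\pi/2]$. Moreover, $w_y>0$ and $\Theta>0$ at the points of $\QQ\cap B_{2R}$ where $u>0$.
\end{lem}

\begin{proof}
Evenness follows from uniqueness. For $l>0$ we have $u_0(x,y)\ge u_0(2l-x,y)$ in $\{x>l\}$. By comparison in this half-plane the inequality persists, which gives the monotonicity in $|x|$. The same argument applies to $|y|$. In polar coordinates, for $\theta_0\in(0,\pi/2)$,
\[
u_0(r,\theta_0-s)\ge u_0(r,\theta_0+s)\quad\text{for } 0\le s\le\pi/2 .
\]
The corresponding values of $u$ coincide for $s=0$ and, by central symmetry, for $s=\pi/2$. Comparison in a wedge gives the monotonicity in $\theta$. These properties pass to $w$ by \eqref{eq:potential}.

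The function $F:=y(u^m)_x-x(u^m)_y$ is nonnegative in $\QQ\cap\{u>0\}$, where it solves a linear parabolic equation with smooth coefficients. For each $t$ the set $\QQ\cap\{u(\cdot,t)>0\}$ is connected, and it contains all the points of $\QQ$ outside a fixed disc. If $F$ vanished at some point of this set, then by the strong maximum principle $u$ would be radial at all earlier times, against (A3). In the same way $(u^m)_y>0$ there, since $u_0$ depends on $y$. Integration in time completes the proof.
\end{proof}

By evenness, $\xi=\int_0^1w_{xx}(sx,y,t)\,ds$, and there is a similar formula for $\eta$. Thus $\xi$ and $\eta$ are continuous, vanish where $u=0$, and are smooth and even in $x$ and $y$ where $u>0$. They satisfy $0\le\eta\le\xi$.

To keep track of the vanishing on the axes we use the harmonic weights $\omega=1$, $\omega=y$ and $\omega=xy$. The associated domains $D_\omega$ are $\RR^2$, $\{y>0\}$ and $\QQ$, respectively. Notice that
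\[
\LL(\omega f)=\omega\,(f_t-\df\,\Delta_\omega f),\qquad \Delta_\omega f:=\Delta f+2\,\frac{\nabla\omega\cdot\nabla f}{\omega}.
\]
On even functions, $\Delta_y$ is the Laplacian of $\RR\times\RR^3$ and $\Delta_{xy}$ is that of $\RR^3\times\RR^3$, acting on functions which are radial in each three-dimensional factor. We fix $k:=4m/(m-1)$. For $r>0$, the function $\phi:=(|X|-r)_+^k$ satisfies
\begin{equation}\label{eq:phi}
\Delta_\omega\phi\le C\phi^{1-2/k}\quad\text{in } B_R .
\end{equation}

\begin{lem}\label{lem:lower}
Let $(\omega,P)$ be either $(y,w_y)$ or $(xy,\Theta)$. There exists $c>0$ such that
\[
P\ge c\,\omega\,w_t\quad\text{in } (D_\omega\cap B_{R/2})\times[0,2T].
\]
\end{lem}

\begin{proof}
Where $u>0$, the quotient $P/\omega$ is a smooth nonnegative solution of $f_t=\df\,\Delta_\omega f$. It is positive off the axes by Lemma \ref{lem:mono}. By the strong maximum principle in $\RR^4$ or $\RR^6$, it is also positive on the axes.

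Take $r=R/2$ in the definition of $\phi$ and consider the barrier
\[
\Psi:=tw_t+\frac{2}{m-1}\,w-\phi .
\]
By \eqref{eq:time}, we have $\phi\le Cu^m$ where $\Psi>0$. Moreover, $\nabla\omega\cdot\nabla w\ge0$ and $\nabla\omega\cdot\nabla w_t\ge0$ in $D_\omega$. Hence, by \eqref{eq:lin} and \eqref{eq:phi},
\[
\LL(\omega\Psi)\le\omega\big(-u^m+\df\,\Delta_\omega\phi\big)\le\omega u^m\big(-1+Cu^{(m-1)/2}\big)\quad\text{where }\Psi>0 .
\]
We may therefore fix $\sigma>0$ such that the points of $(D_\omega\cap\overline{B_R})\times[0,2T]$ with $\Psi>0$ and $u<\sigma$ satisfy $|X|<R$ and $\LL(\omega\Psi)<0$. Next, we choose $\delta>0$ such that $\delta\Psi\le P/\omega$ in the compact set $\{u\ge\sigma\}\cap(\overline{B_R}\times[0,2T])$.

Suppose that $Z:=P-\delta\omega\Psi$ has a negative minimum in $\overline{D_\omega\cap B_R}\times[0,2T]$. At the minimum point $\omega>0$, $\Psi>0$ and $0<u<\sigma$. Then $|X|<R$, $t>0$ and $\LL Z>0$, which is impossible. Thus $P\ge\delta\omega\,tw_t\ge\delta t_*\omega\,w_t$ in $D_\omega\cap B_{R/2}$.
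\end{proof}

\begin{lem}\label{lem:upper}
Let $(\omega,P)$ be either $(1,w_t)$ or $(xy,\Theta)$, and let $0<r_1<r_2\le R/2$. Let $V$ be continuous in $\overline{D_\omega\cap B_{r_2}}\times[0,2T]$, with $V\le0$ where $u=0$ or $\omega=0$. Assume that $V$ is smooth and $\LL V\le0$ at the points of $D_\omega\cap B_{r_2}$ where $u>0$. Then
\[
V\le CP\quad\text{in } (D_\omega\cap B_{r_1})\times[0,2T].
\]
\end{lem}

\begin{proof}
Set $Q:=P/\omega$. This function is continuous and bounded, and $Q\ge cu^m$ by Lemma \ref{lem:lower}. We prove that
\begin{equation}\label{eq:boot}
V\le C\omega\,Q^{\vartheta}
\end{equation}
for finitely many exponents $\vartheta$ increasing from $0$ to $1$, reducing the disc slightly at each step.

\noindent\emph{Step 1: The exponent $\vartheta=0$.} This is trivial if $\omega=1$. If $\omega=xy$, let $h$ be the bounded harmonic function in $\QQ\cap B_{r_2}$ which equals $0$ on the two radii and $\sup V_+$ on the arc. For $\vep>0$ we have $\LL(h+\vep t-V)>0$ where $u>0$, so $h+\vep t-V$ cannot have a negative infimum. Hence $V\le h$. By odd reflection, $h\le Cxy$ in any smaller quarter disc.

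\noindent\emph{Step 2: Improving the exponent.} Assume \eqref{eq:boot} in $D_\omega\cap\overline{B_{r'}}$ for some $\vartheta\in[0,1)$. Let $r<r'$, $\phi=(|X|-r)_+^k$ and $\vartheta':=\min\{1,\vartheta+2/k\}$. Fix $A$ such that $A\omega\phi\ge V$ on $D_\omega\cap\partial B_{r'}$, and set
\[
Z:=\omega\big(KtQ^{\vartheta'}+A\phi\big)-V .
\]
At a negative minimum of $Z$ we have $\omega>0$, $u>0$, $|X|<r'$ and $\phi\le CQ^\vartheta$, with $C$ independent of $K$. Since $\df\le CQ^{4/k}$, \eqref{eq:phi} gives
\[
\df\,\Delta_\omega\phi\le CQ^{4/k+\vartheta(1-2/k)}\le CQ^{\vartheta'}.
\]
On the other hand, $Q$ solves $Q_t=\df\,\Delta_\omega Q$, and so its concave power $Q^{\vartheta'}$ is a supersolution. Therefore $\LL Z\ge\omega(K-CA)Q^{\vartheta'}>0$ if $K$ is large, a contradiction. Thus $Z\ge0$, which gives \eqref{eq:boot} in $D_\omega\cap B_r$ with exponent $\vartheta'$.
\end{proof}

\begin{cor}\label{cor:fixed}
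There exist $R_0,c,C>0$ and $\varrho_0\in(0,1)$ such that, in $(\overline\QQ\cap B_{R_0})\times(-\infty,2T]$,
\begin{gather}
w_x\le Cw_t,\qquad w_y\ge c\,y\,w_t,\label{eq:first}\\
D^2w\ge-Cu^m\,\mathrm{Id},\qquad w_{xy}\ge-C\Theta\ge -Cxy\,\xi,\label{eq:second}\\
c\,u^m\le\xi\le Cu,\qquad \eta\le\varrho_0\,\xi.\label{eq:ratio}
\end{gather}
Moreover, $|D^2w|\le Cu$ and, if $t\le T$,
\begin{equation}\label{eq:holder}
w\le C|X|^2u,\qquad u(x',0,t)\le C\Big(\frac{x'}{x}\Big)^{\alpha}u(x,0,t)\quad\text{for } 0<x'\le x<R_0 .
\end{equation}
\end{cor}

\begin{proof}
The lower bounds for $w_y$ and $\xi$ follow from Lemma \ref{lem:lower}. By \eqref{eq:lin}, Lemma \ref{lem:upper} applies with $\omega=1$ to $V=w_x$ and to $V=-w_{ee}$, with a constant independent of the unit vector $e$. It also applies with $\omega=xy$ to $V=-w_{xy}$, because $u_xu_y\ge0$ in $\QQ$. This proves \eqref{eq:first} and \eqref{eq:second}.

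Next, $\LL(xw_y)=-2\df\,w_{xy}\le C_1\Theta$. Hence the same lemma applies to $V=xw_y-C_1t\Theta$. It gives $\eta\le C(\xi-\eta)$, that is, $\eta\le\varrho_0\xi$.

Since $\Delta w=u$, \eqref{eq:second} yields $|D^2w|\le Cu$. We integrate this bound along segments and use the monotonicity of $u$. We obtain $\xi\le Cu$ and, since $w$ and $\nabla w$ vanish at the origin for $t\le T$, also $w\le C|X|^2u$.

Finally, let $t\le T$ and $U:=u(x,0,t)$. If $U=0$ there is nothing to prove. Otherwise, $u\le CU$ in $B_x\times(-\infty,t]$ by Lemma \ref{lem:mono} and \eqref{eq:time}. The function $(Y,s)\mapsto U^{-1}u(xY,t+x^2U^{1-m}s)$ is then a solution bounded by $C$ in $B_1\times(-\infty,0]$, and it vanishes at $(0,0)$. The H\"older estimate gives the last inequality.
\end{proof}

\section{Flattening of the level sets}\label{sec:flat}

The aim of this section is to show that $\eta/\xi$ tends to zero at the origin, uniformly up to the focusing time and up to the free boundary.

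\begin{prop}\label{prop:flat}
For every $\vep>0$ there exists $\rho>0$ such that $\eta\le\vep\,\xi$ in $B_\rho\times(-\infty,T]$.
\end{prop}

We will compare $\eta$ with $G\xi$, for suitable functions $G=G(x,y)$. The following lemma collects what happens at an extremal point.

\begin{lem}\label{lem:touch}
Let $X_0=(x,y)\in B_{R_0}$, with $x>0$, $t_0\le T$ and $u(X_0,t_0)>0$. Let $G>0$ be of class $C^2$ near $X_0$, and even in $y$ if $y=0$. Assume that $G\xi-\eta$ has a local minimum at $(X_0,t_0)$ relative to $\{t\le t_0\}$, and set
\[
\nu:=\frac{x\,\xi_x}{\xi},\qquad \mu:=\frac{\eta_x}{x\,\xi}=\frac{w_{xy}}{xy\,\xi}.
\]
Then, at this point,
\begin{gather}
x^2\mu=G\nu+xG_x,\qquad \frac u\xi=1+\frac\eta\xi+\nu+yG_y+Gy^2\mu,\label{eq:T1}\\
\frac{2\nu}{x^2}\Big[G-xG_x-G(G+yG_y)\Big]\le\Delta G+\frac2yG_y+\frac{2G_x}{x}(G+yG_y),\label{eq:T2}\\
2\mu\Big[1-G-yG_y-\frac{xG_x}{G}\Big]\le\Delta G+\frac2xG_x+\frac2yG_y .\label{eq:T3}
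\end{gather}
If $y=0$, the quotients by $y$ are understood as limits.
\end{lem}

\begin{proof}
At the minimum $\nabla\eta=\nabla(G\xi)$. The first component gives the first identity. Since $\xi_y/y=\eta_x/x=\mu\xi$, the second component gives $y\eta_y=(yG_y+Gy^2\mu)\xi$. As $u=\Delta w=\xi+x\xi_x+\eta+y\eta_y$, the second identity follows.

By \eqref{eq:lin},
\[
\xi_t=\df\Big(\Delta\xi+\frac2x\xi_x\Big),\qquad \eta_t=\df\Big(\Delta\eta+\frac2y\eta_y\Big).
\]
Therefore $Z:=G\xi-\eta$ satisfies
\[
\frac{Z_t}{\df}-\Delta Z-\frac2yZ_y=\frac{2\xi_x}{x}(G-xG_x)-\frac{2\xi_y}{y}(G+yG_y)-\xi\Big(\Delta G+\frac2yG_y\Big).
\]
The left-hand side is nonpositive at the minimum, also when $y=0$. Dividing by $\xi$ and replacing $\xi_y/(y\xi)=\mu$ by $(G\nu+xG_x)/x^2$, we get \eqref{eq:T2}. If we now substitute $\nu=(x^2\mu-xG_x)/G$ in \eqref{eq:T2}, we get \eqref{eq:T3} with the additional term $-2G_x^2/G\le0$ on the right.
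\end{proof}

For a constant $G<1$, \eqref{eq:T3} says that $w_{xy}\le0$. The next lemma shows that $w_{xy}$ is instead uniformly positive where $w_y$ has its natural size.

\begin{lem}\label{lem:pinch}
For every $\delta\in(0,1)$ there exist $c,\rho>0$ with the following property. Let $X\in\QQ\cap B_\rho$ with $\delta\le x/y\le1/\delta$, and let $t\le T$. If $w_y\ge\delta|X|u>0$ at $(X,t)$, then $w_{xy}\ge c\,u$ at $(X,t)$.
\end{lem}

\begin{proof}
Otherwise, there are points $(X_j,t_j)$ as in the statement with $r_j:=|X_j|\to0$ and $w_{xy}\le u/j$. Set $U_j:=u(X_j,t_j)$, which tends to zero, and
\[
u_j(X,t):=\frac{u(r_jX,t_j+r_j^2U_j^{1-m}t)}{U_j},\qquad w_j(X,t):=\frac{w(r_jX,t_j+r_j^2U_j^{1-m}t)}{r_j^2U_j}.
\]
These pairs solve \eqref{eq:dual}. Along a subsequence, $X_j/r_j\to X_*=(x_*,y_*)\in\QQ$.

\noindent\emph{Step 1: The limit.} By Lemma \ref{lem:mono}, \eqref{eq:time} and Corollary \ref{cor:fixed}, the functions $u_j$, $w_j$ and $D^2w_j$ are uniformly bounded for $t\le0$ in the rectangle centred at the origin with vertex $X_j/r_j$. Let $E:=\{|x|<x_*,\,|y|<y_*\}$. By the H\"older and Schauder estimates, we may assume that $(u_j,w_j,D^2w_j)\to(\bar u,\bar w,D^2\bar w)$ locally uniformly in $E\times(-\infty,0]$.

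The limit solves \eqref{eq:dual}, has the monotonicity properties of Lemma \ref{lem:mono}, and satisfies $\bar u(0,0)=0$ and $|D^2\bar w|\le C\bar u$. After rescaling, the constants in \eqref{eq:second} become $CU_j^{m-1}$ and $Cr_j^2$. Hence $\bar w$ is convex in $X$, and $\bar w_{xy}\ge0$ in $E\cap\QQ$. Finally, $\partial_yw_j(X_j/r_j,0)\ge\delta$, so that $\bar w_y(\cdot,0)\ge\delta/2$ at the points of $E$ close to $X_*$. By \eqref{eq:ratio}, these points belong to the set
\[
\Omega:=\{X\in E\cap\QQ:\bar u(X,0)>0\},
\]
which is open, and connected by monotonicity.

\noindent\emph{Step 2: $\bar w_{xy}(\cdot,0)>0$ in $\Omega$.} If not, \eqref{eq:lin} and the strong maximum principle give $\bar w_{xy}=0$ and $\bar u_x\bar u_y=0$ in $\Omega\times\{0\}$. Since $D^2\bar w=0$ where $\bar u=0$, we have
\[
\bar w(x,y,0)=F_1(x)+F_2(y),\qquad \bar u(x,y,0)=F_1''(x)+F_2''(y)\quad\text{in } E\cap\QQ .
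\]
The functions $F_i''$ are continuous and nonnegative, and $F_i'(0)=F_i''(0)=0$. We know that $F_2'\not\equiv0$, and the inequality $y\bar w_x\ge x\bar w_y$ then gives $F_1'\not\equiv0$. Moreover, $F_i''$ is smooth where it is positive, because $\bar u$ is. Hence there are $x_1$ and $y_1$ such that $F_1'',F_1'''>0$ at $x_1$ and $F_2'',F_2'''>0$ at $y_1$. Then $(x_1,y_1)\in\Omega$ and $\bar u_x\bar u_y>0$ there, a contradiction.

\noindent\emph{Step 3: Reaching the vertex.} We have no upper bound for $u_j$ outside $E$, so we conclude with a barrier which needs only a lower bound. Fix $(x',y')\in\Omega$. By monotonicity, there are $c_1,s_1>0$ such that $u_j\ge c_1$ in $\{x\ge x',\,y\ge y'\}\times[-s_1,0]$ for large $j$. Choose $Y\in\Omega$ with $d:=|Y-X_*|$ so small that $B_{3d}(Y)\subset\{x>x',\,y>y'\}$. Let $\Theta_j$ and $\LL_j$ be associated with $w_j$, and set
\[
W_j:=\partial_{xy}w_j+Cr_j^2\,\Theta_j,
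\]
with $C$ as in \eqref{eq:second}. Then $W_j\ge0$ and $\LL_jW_j\ge0$ in $B_{3d}(Y)\times[-s_1,0]$. By Step 2, after reducing $s_1$, there are $d_1\in(0,d)$ and $c_2>0$ such that $W_j\ge c_2$ in $\overline{B_{d_1}(Y)}\times[-s_1,0]$ for large $j$.

Let $g:=4d^2(1+t/s_1)-|X-Y|^2$, and let $q>2$. Where $g>0$ and $t\le 0$,
\[
\LL_j(g^q)=qg^{q-2}\Big[g\Big(\frac{4d^2}{s_1}+4\df_j\Big)-4(q-1)\,\df_j\,|X-Y|^2\Big],\qquad \df_j\ge mc_1^{m-1}.
\]
This is negative for $|X-Y|\ge d_1$ if $q$ is large, independently of $j$. By comparison in the annulus $\{d_1<|X-Y|<2d\}$, we get $W_j\ge c_2\,(g_+/4d^2)^q$ there. Thus $W_j(X_j/r_j,0)$ is bounded away from zero. But this quantity is at most $1/j+Cr_j^2$, which is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Let $\varrho$ be the limit, as $\rho\to0$, of the supremum of $\eta/\xi$ over the points of $B_\rho\times(-\infty,T]$ where $u>0$. By \eqref{eq:ratio}, $\varrho<1$. Assume by contradiction that $\varrho>0$. Below, $c$ and $C$ may depend on $\varrho$, but not on $\vep$ or $\rho$. We take $\vep>0$ small, then $\rho>0$ small depending on $\vep$, and we define
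\[
G:=\varrho+\vep\Big(\frac{4h}{\rho^2}-1\Big),\qquad h:=x^2+y^2-xy,\qquad Z:=G\xi-\eta\quad\text{in } \overline{\QQ\cap B_\rho}\times[0,T].
\]
On the arc $|X|=\rho$ we have $G\ge\varrho+\vep$, and so $Z\ge0$. Near the origin $G\le\varrho-\vep/2$, and so $Z$ takes negative values. Hence $Z$ has a negative minimum at a point where $u>0$ and $0<|X|<\rho$. This point is not on an axis, since there $\xi$ and $\eta$ have zero normal derivative, while $G$ has negative inward derivative.

We apply Lemma \ref{lem:touch}. The bracket in \eqref{eq:T3} equals $1-\varrho+O(\vep)$, and thus
\[
\big(2(1-\varrho)+O(\vep)\big)\,\mu\le\frac{8\vep}{\rho^2}\Big(6-\frac xy-\frac yx\Big).
\]
By \eqref{eq:second}, $\mu\ge-C$. Taking $\rho^2$ much smaller than $\vep$, we deduce
\begin{equation}\label{eq:small}
\frac xy+\frac yx\le7,\qquad \mu\le\frac{C\vep}{\rho^2}.
\end{equation}
Then \eqref{eq:T1} gives $\nu\le C\vep$ and $u\le3\xi$. Since $\eta>G\xi\ge\varrho\,\xi/2$, it follows that $w_y=y\eta\ge c|X|u$. Lemma \ref{lem:pinch} and \eqref{eq:ratio} now yield $w_{xy}\ge cu\ge c'\xi$, that is, $\mu\ge c'/(xy)\ge c'/\rho^2$. This contradicts \eqref{eq:small} if $\vep$ is small.
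\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

It remains to turn Proposition \ref{prop:flat} into a sharp estimate.

\begin{prop}\label{prop:sharp}
There exist $\rho,C>0$ such that $\eta\le C(|x|+y^2)\,\xi$ in $B_\rho\times(-\infty,T]$.
\end{prop}

Let $\vep>0$, to be chosen. We replace $u$ and $w$ by $u(\rho X,\rho^2t)$ and $\rho^{-2}w(\rho X,\rho^2t)$, with $\rho$ small, and we still denote the focusing time by $T$. Recall that $u$ is uniformly small near the origin for $t\le T$. By Proposition \ref{prop:flat} and \eqref{eq:second}, we may therefore assume that
\begin{equation}\label{eq:dil}
\eta\le\vep\,\xi,\qquad \frac{w_{xy}}{xy}\ge-\vep\,\xi,\qquad D^2w\ge-\vep u\,\mathrm{Id}\qquad\text{in } B_2\times(-\infty,T].
\end{equation}
The constants in \eqref{eq:holder} are not affected by this dilation. We work in $S:=[0,1]\times[-1,1]$, and for $\ell,\delta\in(0,1]$ we set
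\[
\lambda(y):=\ell y^2+\delta .
\]
The first step is to show that $w$ grows superquadratically in $x$ outside the region $\{x<\lambda(y)\}$.

\begin{lem}\label{lem:growth}
There exists $n\ge2$, depending only on $m$ and $u_0$, with the following property. Assume \eqref{eq:dil} with $\vep\le1/(16n)$, and suppose that
\begin{equation}\label{eq:ind}
\eta\le\frac{\ell}{n^2}\big(x+\lambda(y)\big)\,\xi\quad\text{in } S\times(-\infty,T].
\end{equation}
Then $u\ge\big(1+\frac1{4n}\big)\xi$ at the points of $S\times(-\infty,T]$ where $x\ge\lambda(y)$.
\end{lem}

\begin{proof}
Fix such a point, with $y\ge0$. We omit the time variable, and set $U:=u(x,y)$ and $x_1:=x/n$. Consider the curve
\[
\chi(s):=x_1+\frac\ell n\,(y^2-s^2),\qquad 0\le s\le y .
\]
Since $\ell y^2\le x$, we have $x_1\le\chi\le2x_1$. Also $\lambda(s)\le x\le n\chi(s)$. Hence \eqref{eq:ind} gives $w_y\le2\ell n^{-1}s\,w_x$ at $(\chi(s),s)$, so that $w(\chi(s),s)$ is nonincreasing in $s$. Using \eqref{eq:holder} and $u(x,0)\le U$, we obtain
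\[
w(x_1,y)\le w(2x_1,0)\le Cx_1^2\,u(2x_1,0)\le Cx_1^2\,n^{-\alpha}U .
\]
On the segment $[0,x]\times\{y\}$ we have $-\vep U\le w_{xx}\le(1+\vep)U$, by \eqref{eq:dil} and monotonicity. Since $w\ge0$, Taylor's formula in $[x_1/2,x_1]$ gives $w_x(x_1/2,y)\le(Cn^{-\alpha}+\vep)\,x_1U$. Therefore
\[
w_x(x,y)\le(Cn^{-\alpha}+\vep)\,x_1U+(1+\vep)\Big(x-\frac{x_1}2\Big)U\le\Big(1-\frac1{2n}+\frac{Cn^{-\alpha}}{n}+2\vep\Big)xU .
\]
If $n$ is such that $Cn^{-\alpha}\le1/8$, we conclude that $\xi\le\big(1-\frac1{4n}\big)U$.
\end{proof}

\subsection*{Construction of the barrier.} Let $\gamma:=1/(16n)$ and $M:=3/\gamma$. For $K>0$ we define in $S$
\begin{equation}\label{eq:G}
G_\delta:=
\begin{cases}
K\big[(M+3)\lambda-x-x^{3/2}\big] &\text{if } x\le\lambda(y),\\[2pt]
K\big[M\lambda^{1+\gamma}x^{-\gamma}+2x-x^{3/2}\big] &\text{if } x\ge\lambda(y).
\end{cases}
\end{equation}
The function $x\mapsto M\lambda^{1+\gamma}x^{-\gamma}$ is convex, and its tangent at $x=\lambda$ is $(M+3)\lambda-3x$. Hence the two expressions agree when $x=\lambda$, and the second one lies above the first for all $x>0$. Moreover,
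\begin{equation}\label{eq:Gbounds}
K\max\{x,\lambda\}\le G_\delta\le K(M+3)(x+\lambda).
\end{equation}
The term $-x^{3/2}$ is the integrable defect. It changes $G_\delta$ only by a bounded factor, and it absorbs all the lower order errors.

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
In this proof $C$ denotes constants which depend only on $n$. We choose $\ell$ small, then $K$ small, and then $\vep$ small, all independently of $\delta$. In particular, we require
\begin{equation}\label{eq:const}
6(M+3)\ell\le1,\qquad 2K(M+3)\le\frac{\ell}{n^2},\qquad \vep\le\frac{K\ell}{8}.
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\eta\le G_\delta\,\xi\quad\text{in } S\times(-\infty,T],\qquad\text{for }\delta=2^{-j},\ j=0,1,2,\dots
\end{equation}
The proposition follows from \eqref{eq:claim} and \eqref{eq:Gbounds} by letting $j\to\infty$ and undoing the dilation.

\noindent\emph{Step 1: The induction.} For $\delta=1$ the claim follows from \eqref{eq:dil}, since $G_1\ge K\ge\vep$. Assume that it holds for $2\delta$, and write $G=G_\delta$. By \eqref{eq:Gbounds} and \eqref{eq:const}, condition \eqref{eq:ind} holds for $\delta$, so Lemma \ref{lem:growth} is available.

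Suppose that $Z:=G\xi-\eta$ has a negative minimum in $S\times[0,T]$. At the minimum point $u>0$. This point does not lie on $\{x=1\}$ or $\{|y|=1\}$, where $G\ge K\ell\ge\vep$. It does not lie on $\{x=0\}$ either, where $Z_x=-K\xi<0$. Two cases remain.

\noindent\emph{Step 2: The case $0<x<\lambda(y)$.} Here $G\ge K(M+1)\lambda$. Therefore $0\le-xG_x/G\le1$, and also $0\le G+yG_y\le CK$. For small $K$, the bracket in \eqref{eq:T3} thus lies in $[0,2]$. Since $\mu\ge-\vep$ by \eqref{eq:dil}, the left-hand side of \eqref{eq:T3} is at least $-4\vep$. On the other hand,
\[
G_{xx}\le0,\qquad \frac2xG_x\le-2K,\qquad G_{yy}+\frac2yG_y=6K(M+3)\ell\le K .
\]
Hence \eqref{eq:T3} gives $-4\vep\le-K$, which contradicts \eqref{eq:const}.

\noindent\emph{Step 3: The case $x\ge\lambda(y)$.} The second expression in \eqref{eq:G} is smooth, lies above $G$ and equals $G$ at our point. So we may apply Lemma \ref{lem:touch} to it, even if $x=\lambda(y)$. Set $E:=M\lambda^{1+\gamma}x^{-\gamma}\le Mx$. Using $y\lambda'\le2\lambda$ and $(\lambda')^2\le4\ell\lambda$, we find
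\[
G+|yG_y|\le CKx,\qquad |G_x|\le CK,\qquad G_{yy}+\frac2yG_y\le CK\ell .
\]
Lemma \ref{lem:growth}, \eqref{eq:T1} and \eqref{eq:dil} give
\[
4\gamma\le\frac u\xi-1\le\vep+CK+\Big(1+\frac{G^2y^2}{x^2}\Big)\nu,\qquad\text{with}\quad\frac{G^2y^2}{x^2}\le CK^2 .
\]
Hence $\nu\ge2\gamma$ if $K$ and $\vep$ are small. Furthermore, for small $K$,
\[
G-xG_x-G(G+yG_y)\ge K\Big[(1+\gamma)E+\frac12x^{3/2}\Big]-CK^2x^2\ge KE .
\]
Finally, $G_{xx}=K\big[\gamma(1+\gamma)Ex^{-2}-\frac34x^{-1/2}\big]$. Inserting these estimates in \eqref{eq:T2}, dividing by $K$ and recalling that $x\le1$, we arrive at
\[
\frac{4\gamma E}{x^2}\le\frac{\gamma(1+\gamma)E}{x^2}-\frac34+C(\ell+K).
\]
This is false if $\ell$ and $K$ are small. Thus $Z\ge0$, and \eqref{eq:claim} is proved.
\end{proof}

We can now return to the original variables and locate the free boundary.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By symmetry we take $x,y\ge0$, small and not both zero. Let $C$ be the constant in Proposition \ref{prop:sharp}, and set $x_1:=x+y^2$ and $\chi(s):=x_1+C(y^2-s^2)$ for $0\le s\le y$. Since $s^2\le\chi(s)$, we have $w_y\le2Cs\,w_x$ at $(\chi(s),s)$ for $t\le T$. Thus $w(\chi(s),s,t)$ is nonincreasing in $s$. With $C_1:=1+C$, it follows that
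\[
w(x,y,t)\le w(x_1,y,t)\le w(C_1x_1,0,t)\quad\text{for } t\le T .
\]
As $w(X,t)=0$ exactly when $t\le\tau(X)$, and $\tau\le T$, we deduce
\begin{equation}\label{eq:tau1}
\tau(x,y)\ge\tau\big(C_1(x+y^2),0\big).
\end{equation}

Next we use the two inequalities in \eqref{eq:first}, with the constants $c$ and $C$ appearing there. By the first one, $s\mapsto w(s,0,T-Cs)$ is nonincreasing, and it vanishes at $s=0$. By the second one, $s\mapsto w(0,s,t-cs^2/2)$ is nondecreasing for every $t\in(T,2T]$, and it is positive at $s=0$. Hence
\begin{equation}\label{eq:tau2}
T-\tau(x,0)\le Cx,\qquad T-\tau(0,y)\ge\frac c2\,y^2 .
\end{equation}

The upper bound in \eqref{eq:main} follows from \eqref{eq:tau1} and the first inequality in \eqref{eq:tau2}. For the lower bound, we apply \eqref{eq:tau1} at the point $(0,\sqrt{x/C_1})$ and get
\[
T-\tau(x,0)\ge T-\tau\big(0,\sqrt{x/C_1}\big)\ge\frac{c}{2C_1}\,x .
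\]
Since $\tau(x,y)\le\min\{\tau(x,0),\tau(0,y)\}$ by Lemma \ref{lem:mono}, this and \eqref{eq:tau2} complete the proof of (i).

Finally, $\tau$ is nonincreasing along rays, so (i) shows that $H(t)\subset B_\rho$ when $t$ is close to $T$. Part (ii) then follows from (i) and the identity $H(t)=\{\tau\ge t\}$.
\end{proof}

\end{document}
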